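\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem,bbm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\roman*.}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Zp{\Z_{(p)}}
\def\uF{\underline{\F}}
\def\1{\mathbbm{1}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\fC{\mathsf{C}}
\def\fV{\mathsf{V}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\e{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
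\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\colim}{colim}

\title{Formal groups and the stable range of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the range of homological stability, at every odd prime $p$, for the special linear groups of every number ring. For each $s\geq 2$ we find the least $n$ for which the $p$-local homology of $\SL_n$ is unstable in degree $n-s$. The optimal slope is $1-2/(p(q-1))$, where $q$ is the least norm of a prime above $p$.

For the integers, this range is the vanishing line of the Adams--Novikov spectral sequence. We explain the agreement by constructing an $E_\infty$-map from the chains of the groups $\GL_n(\Z)$, twisted by the determinant, to the cochains of the moduli stack of formal groups. At odd primes its image contains the whole $1$-line and all powers of $\beta_1$.
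\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homology of an arithmetic group such as $\SL_n(\Z)$ is independent of $n$ in a range of degrees, but the true extent of this range is rarely known. For general linear groups, the $E_\infty$-structure given by block sum has led to large improvements on the classical ranges. Block sum does not give special linear groups such a structure. However, their homology is the homology of general linear groups with twisted coefficients. Bernard \cite{Ber23} developed homology operations for this situation, and she proposed $\SL_n(\Z)$ as an application.

In this work we find the stable range of $\SL_n$ over every number ring at every odd prime. The answer is governed by formal groups.

\subsection{Overview of earlier results}

A sequence of groups is stable with \emph{slope} $\lambda$ if the $n$th group has stable homology in degrees $d\leq\lambda n-c$, for a constant $c$. Van der Kallen \cite{vdK80} proved stability of slope $1/2$ for linear groups over rings of finite stable rank. With rational coefficients, Li and Sun \cite{LS19} obtained slope $1$ over number rings by automorphic methods.

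Using the cellular methods of Galatius--Kupers--Randal-Williams \cite{GKRWa,GKRWb}, Kupers--Miller--Patzt \cite{KMP22} proved that $\GL_n(\Z)$ is stable with slope $1$ after inverting $2$, and with slope $2/3$ integrally. Bernard--Miller--Sroka \cite{BMS24} extended the first statement to many other rings. Wang \cite{Wan26} showed that the second is optimal at the prime $2$, using the stability Hopf algebra of Randal-Williams \cite{RW25}. For the odd torsion in the homology of $\SL_n(\Z)$, we know of no earlier slope better than $1/2$.

\subsection{Overview of results}

Fix an odd prime $p$. For a power $q$ of $p$ and $i\geq 0$, put
$$N_{2i}(q)\coloneqq ip(q-1),\qquad N_{2i+1}(q)\coloneqq (ip+1)(q-1).$$
For $s\geq 1$, the number $N_s(q)$ is strictly increasing in both $s$ and $q$.

\begin{thm}\label{thm:main}
Let $\cO$ be the ring of integers of a number field, and let $q$ be the least norm of a prime of $\cO$ above $p$. For $s\geq 2$, consider the map
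$$H_{n-s}(\SL_n(\cO);\Zp)\to H_{n-s}(\SL_\infty(\cO);\Zp).$$
\begin{enumerate}
\item It is an isomorphism if $n<N_s(q)$.
\item It is not injective if $n=N_s(q)$.
\item It is an isomorphism if there is no prime $\p$ above $p$ such that $|\cO/\p|-1$ divides $n$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:slope}
Let $\lambda=1-\frac{2}{p(q-1)}$. Then $H_d(\SL_n(\cO);\Zp)$ is stable for $d\leq\lambda n-1$, and stability fails for every slope greater than $\lambda$.
\end{cor}

When $q=p$, the numbers $N_s(p)$ describe the vanishing line of the $p$-local Adams--Novikov $E_2$-page \cite[\S4.4]{Rav86}. The classes on that line are $\beta_1^i$ and $\alpha_1\beta_1^i$. Our second result shows that these classes come from the homology of $\GL_n(\Z)$.

\begin{thm}\label{thm:AN}
There is a homomorphism of bigraded rings
$$\e\colon\bigoplus_{n,s}H_{n-s}(\GL_n(\Z);\det)\to\bigoplus_{n,s}\Ext^{s,2n}_{MU_*MU}(MU_*,MU_*),$$
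induced by a map of $E_\infty$-algebras. After localizing at an odd prime, it has the following properties.
\begin{enumerate}
\item For $n\geq 2$, the group $\Ext^{1,2n}$ is generated by the image of the fundamental class of the subgroup $\Z^{n-1}$ generated by the elementary matrices $e_{12},\dots,e_{1n}$.
\item The image of $\e$ contains $\beta_1^i$ and $\alpha_1\beta_1^i$ for all $i\geq 0$.
\end{enumerate}
\end{thm}

We do not determine the full image of $\e$, and we do not treat stability at the prime $2$.

\subsection{Idea of proof}

A formal group $G$ and a lattice $V$ of rank $n$ determine an $n$-dimensional formal group $G\otimes V$. Its zero section has an Euler class in degree $n$, and pairing with this class defines $\e$ (Section \ref{sec:euler}). The unstable classes are products of one class in rank $q-1$ and of a Dyer--Lashof operation on it. As in \cite{Wan26}, they are detected in the cohomology of a small Hopf algebra.

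To prove stability we replace $\cO$ by $R=\cO\otimes\Zp$. Suslin's stability theorem for Volodin spaces shows that this does not change the unstable homology in degrees at most $n-2$ (Section \ref{sec:global}). The additional units of $R$ let us compute the twisted stability Hopf algebras in low ranks (Sections \ref{sec:filtration} and \ref{sec:local}). Their duals have no relations below rank $p(q-1)$, and this implies the whole vanishing range (Appendix \ref{app}).

\subsection{Examples}

\begin{exmp}
The groups $H_4(\SL_6(\Z))$, $H_5(\SL_8(\Z))$, $H_8(\SL_{12}(\Z))$, and so on, are unstable at the prime $3$. With $\Z[1/2]$-coefficients the optimal slope for $\SL_n(\Z)$ is exactly $2/3$. Thus the slope $1$ theorem for $\GL_n(\Z)$ does not extend to $\SL_n(\Z)$. In degrees at most $n-2$, the first group that is unstable at $5$ is $H_{18}(\SL_{20}(\Z))$.
\end{exmp}

\begin{exmp}
The range depends on how $p$ splits. For $\Z[i]$ and $p=3$ we have $q=9$. The optimal slope is $11/12$, and the first unstable group in degrees at most $n-2$ is $H_{22}(\SL_{24}(\Z[i]))$.
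\end{exmp}

\section{Preliminaries}\label{sec:prelim}

Throughout, $\F$ is an algebraic closure of $\F_p$ and $R=\cO\otimes\Zp$. The ring $R$ is a semilocal principal ideal domain. A \emph{residue character} is a ring homomorphism $\iota\colon R\to\F$, or its restriction to $R^\times$. We write $q(\iota)=|\iota(R)|$. By the Chinese remainder theorem, $R^\times$ surjects onto the product of the groups $(R/\p)^\times$, each of which is nontrivial. Hence a residue character that is a power of $\iota$ on $R^\times$ factors through the same residue field, and it equals $\iota^{p^a}$ with $1\leq p^a\leq q(\iota)/p$.

Let $\fV$ be the groupoid of finitely generated free $R$-modules. Functors from $\fV$ to chain complexes over $\F$ have the Day convolution
$$(T\circledast T')(V)=\bigoplus_{V=V'\oplus V''}T(V')\otimes T'(V'').$$
Its unit $\1$ is supported on the zero module. The constant functor $\uF$ is an augmented commutative monoid.

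For a character $\chi\colon R^\times\to\F^\times$, we also write $\chi$ for the representation $\chi\circ\det$, and we put
$$\Phi_\chi(T)\coloneqq\bigoplus_{n\geq 0}C_*(\GL_n(R);\chi\otimes T(R^n)),\qquad A_\chi\coloneqq\Phi_\chi(\uF).$$
We call $n$ the \emph{weight}, and we write $H_{n,d}$ for homology in weight $n$ and degree $d$. By Shapiro's lemma, $\Phi_\chi$ is symmetric monoidal up to quasi-isomorphism, provided that the symmetry between weights $m$ and $n$ is multiplied by $\chi(-1)^{mn}$. Thus $A_\chi$ is a twisted $E_\infty$-algebra of the kind studied in \cite{Ber23}. When $\chi(-1)=-1$, shifting weight $n$ down by $n$ degrees makes it an ordinary graded $E_\infty$-algebra. Duality of $R$-modules gives $A_\chi\simeq A_{\chi^{-1}}$.

For an $\uF$-module $T$ we use the bar construction to define
$$Y_\chi(T)\coloneqq\Phi_\chi(B(\1,\uF,T))\simeq\F\otimes^{\mathbb L}_{A_\chi}\Phi_\chi(T).$$
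This functor is exact and preserves quasi-isomorphisms. Through the shuffle product, a pairing of $\uF$-modules induces a pairing after applying $Y_\chi$. Following \cite{RW25}, we call
$$\Delta_\chi\coloneqq\bigoplus_nH_{n,n}(Y_\chi(\1))$$
the \emph{stability Hopf algebra}.

We often use that a central element of a group acts trivially on its homology with any coefficients. Applied to scalar matrices, this shows that $A_\chi$ and $Y_\chi(\1)$ are acyclic in weight $n$ unless $\chi^n=1$.

\section{Euler classes of formal groups}\label{sec:euler}

\subsection{The construction}

Let $\fC$ be a small category and $k$ a functor from $\fC$ to commutative rings. A $k$-module $M$ is a functor to abelian groups with natural $k(c)$-module structures. We write $R\Gamma(\fC;M)$ for its derived limit and $H^*(\fC;M)=\Ext^*_k(k,M)$ for its cohomology.

Let $\cA$ be a functor to augmented $k$-algebras such that $\cA(c)\cong k(c)[[x_1,\dots,x_n]]$, and such that morphisms carry coordinate systems to coordinate systems. Let $\m$ be the augmentation ideal, and let
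$$D\coloneqq\colim_j\Hom_k(\cA/\m^j,k)$$
be the continuous dual of $\cA$. It is an $\cA$-module containing $k$.

The Koszul complex on $x_1,\dots,x_n$ shows that $\Tor^{\cA}_*(k,D)$ is concentrated in degree $n$. In that degree, the inclusion $k\subset D$ identifies it with $\Tor_n^{\cA}(k,k)=\bigwedge^n(\m/\m^2)$. The Koszul resolution is split over $k(c)$, so the bar complex $B(k,\cA,D)$, formed over $k$, also computes these groups.

\begin{defn}
The \emph{Euler class} of $\cA$ is the element of $H^n(\fC;\bigwedge^n(\m/\m^2))$ given by the composition
$$k\to D\to k\otimes^{\mathbb L}_{\cA}D\simeq\textstyle\bigwedge^n(\m/\m^2)[n].$$
\end{defn}

Let $R_0$ be either $\Z$ or $R$, and suppose that $k$ takes values in $R_0$-algebras. Let $G$ be a formal $R_0$-module over $k$. This means a one-dimensional commutative formal group, natural in $c$, with an action of $R_0$ that induces the given action on the Lie algebra. Let $\omega$ be its cotangent line.

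If $V$ is a free $R_0$-module of rank $n$, then $\GL(V)$ acts on $G\otimes_{R_0}V$. The Euler class of its ring of functions lies in
$$H^n(\fC\times B\GL(V);\omega^n\otimes{\det}^{-1}).$$
The slant product with this class is a map
$$\e\colon H_{n-s}(\GL_n(R_0);\det)\to H^s(\fC;\omega^n),$$
which is natural in $\fC$. If $k$ takes values in $\F$-algebras and $R$ acts through $\iota$, we extend scalars and obtain a map on $H_*(\GL_n(R);\iota)$.

\begin{prop}\label{prop:Einfty}
The maps $\e$ are induced by a map of graded $E_\infty$-algebras
$$\bigoplus_nC_*(\GL_n(R_0);\det)[-n]\to\bigoplus_nR\Gamma(\fC;\omega^n).$$
\end{prop}

\begin{proof}
Let $\cB(V)$ be the bar complex $B(k,\cA,D)$ for $G\otimes V$. Shuffle products make $\cB$ a lax symmetric monoidal functor from the groupoid of free modules to complexes of $k$-modules. The maps
$$k\to\cB(V)\leftarrow\tau_{\geq n}\cB(V)\to\omega^n\otimes(\det V)^{-1}[n]$$
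are monoidal transformations, and the last two are quasi-isomorphisms. In the derived $\infty$-category we therefore have a transformation of lax symmetric monoidal functors $\det V[-n]\to R\Gamma(\fC;\omega^n)$. The target depends only on the rank of $V$. Taking homotopy colimits over the modules of each rank gives the result.
\end{proof}

\subsection{The stabilizer of a vector}

Let $E=R_0\oplus V$, where $V$ has rank $m\geq 1$. Let $P=V^*\rtimes\GL(V)$ be the subgroup of $\GL(E)$ fixing $R_0$ pointwise. It acts on the affine space of functionals $\ell\in E^*$ that restrict to the identity on $R_0$. The cocycle
$$(\ell_0,\dots,\ell_m)\mapsto(\ell_1-\ell_0)\wedge\dots\wedge(\ell_m-\ell_0)$$
defines a class $\vol\in H^m(P;\det^{-1})$.

In this subsection $\cA$, $\m$ and $D$ refer to $G$ itself. If $x$ is a coordinate, then $\m\otimes_{\cA}D$ is the continuous dual of $x^{-1}\cA$. We have an exact sequence
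\begin{equation}\label{eq:residue}
0\to\omega\to\m\otimes_{\cA}D\to D\to 0.
\end{equation}
Let $\delta\colon H^0(\fC;\omega^m\otimes D)\to H^1(\fC;\omega^{m+1})$ be the connecting map for its tensor product with $\omega^m$.

\begin{lem}\label{lem:stabilizer}
For $z\in H_m(P;\det)$ there is a section $\kappa(z)\in H^0(\fC;\omega^m\otimes D)$ such that $\e(z)=\pm\delta\kappa(z)$. At an object where $G$ is the additive formal module with coordinate $x$, the section $\kappa(z)$ is $\pm\langle\vol,z\rangle$ times the functional that extracts the coefficient of $x^m$. The same holds after extending scalars to $\F$.
\end{lem}

\begin{proof}
Write $\cA_E$ and $D_E$ for the objects attached to $G\otimes E$. The inclusion $G\subset G\otimes E$ gives a surjection $\cA_E\to\cA$, and $P$ acts trivially on $\cA$. The Koszul complex on the $m$ coordinates that vanish on $G$ shows that
$$\cA\otimes^{\mathbb L}_{\cA_E}D_E\simeq\omega^m\otimes{\det}^{-1}\otimes D[m]$$
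as $\cA$-modules. The map $k\to D_E\to\cA\otimes^{\mathbb L}_{\cA_E}D_E$ is then a cohomology class of $\fC\times BP$, and we define $\kappa(z)$ as its slant product with $z$. The Euler class is the composition of this map with the one induced by $D\to k\otimes_{\cA}^{\mathbb L}D\simeq\omega[1]$. The latter is the class of \eqref{eq:residue}, which proves the first statement.

For the additive module, $\cA\otimes^{\mathbb L}_{\cA_E}D_E$ is represented $P$-equivariantly by the Koszul complex $\bigwedge^*V^*\otimes\Gamma^*E$, where $\Gamma$ denotes divided powers. The map from $k$ lands in the summand with terms $\bigwedge^iV^*\otimes\Gamma^iE$. After dualizing this summand and tensoring with $\bigwedge^mV^*$, we obtain the Koszul resolution
$$0\to\textstyle\bigwedge^mV^*\to\bigwedge^{m-1}V^*\otimes E^*\to\dots\to\Sym^mE^*\to k\to 0.$$
We must show that the projection of this resolution onto its leftmost term represents $\vol$.

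Let $h_j$ be the complete homogeneous symmetric polynomial of degree $j$. We map the chains of the full simplex on the affine space to the resolution by
$$(\ell_0,\dots,\ell_i)\mapsto(\ell_1-\ell_0)\wedge\dots\wedge(\ell_i-\ell_0)\otimes h_{m-i}(\ell_0,\dots,\ell_i).$$
This is a chain map, because the wedge factors of the faces have alternating sum zero and
$$h_{d}(\ell_0,\dots,\widehat{\ell_j},\dots,\ell_i)-h_{d}(\ell_1,\dots,\ell_i)=(\ell_0-\ell_j)h_{d-1}(\ell_0,\dots,\ell_i).$$
It is equivariant, it preserves the augmentations, and in degree $m$ it is the cocycle $\vol$.
\end{proof}

\subsection{The additive formal module}\label{sec:additive}

Fix a residue character $\iota$, and put $q=q(\iota)$. Over any $\F$-algebra, $R$ acts on the additive formal group through $\iota$. This action commutes with the automorphisms
$$x\mapsto x+\xi x^q,\qquad \xi^p=0,$$
which form the Frobenius kernel $\mathbb G_{a(1)}$.

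Let $\fC_\iota$ be the category whose objects are countable $\F$-algebras, and whose morphisms are algebra maps together with such an automorphism over the target. Then $\omega$ is trivial. The cohomology $H^*(\fC_\iota;k)=H^*(\mathbb G_{a(1)};\F)$ is the tensor product of an exterior algebra on $y=[\xi]$ and a polynomial algebra on a class of degree $2$ \cite[I.4.27]{Jan03}.

On classes of homological degree $-1$, the lower-indexed Dyer--Lashof operation $\beta Q_{p-1}$ is a nonzero multiple of the Steenrod operation $\beta P^0$ \cite{May70}.

\begin{lem}\label{lem:detect}
The class $\beta Q_{p-1}(y)$ generates $H^2(\mathbb G_{a(1)};\F)$. If $m=q-2$ and $z\in H_m(P;\iota)$, then $\e(z)=\pm\langle\vol,z\rangle y$.
\end{lem}

\begin{proof}
The class $y$ extends to $\mathbb G_a$, where it has weight $1$ for the scaling action. There $\beta P^0y$ has weight $p$, and it is nonzero because it is nonzero on the subgroup $\F_p$. The weight $p$ part of $H^2(\mathbb G_a;\F)$ restricts isomorphically onto $H^2(\mathbb G_{a(1)};\F)$ \cite[I.4.27]{Jan03}. This gives the first statement.

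For the second, lift the functional in Lemma \ref{lem:stabilizer} to the functional on $x^{-1}\cA$ that extracts the coefficient of $x^{q-2}$. Its coboundary is found by evaluating on $x^{-1}$. Since
$$(x+\xi x^q)^{-1}=x^{-1}-\xi x^{q-2}+\cdots,$$
the coboundary is $\pm[\xi]$.
\end{proof}

\subsection{The universal formal group}\label{sec:universal}

Let $\fC$ be the category of formal group laws over countable rings. A morphism is a ring map together with an isomorphism of formal group laws over the target. The universal law over the Lazard ring $L$ maps to every object, so its iterated coproducts compute derived limits. The resulting complex is a cobar complex, and it gives the usual identification
$$H^s(\fC;\omega^n)\cong\Ext^{s,2n}_{MU_*MU}(MU_*,MU_*).$$
With $R_0=\Z$, Proposition \ref{prop:Einfty} now provides the map in Theorem \ref{thm:AN}.

\begin{proof}[Proof (of Theorem \ref{thm:AN}, Statement i)]
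Let $m=n-1$, and let $z$ be the fundamental class of $V^*=\Z^m\subset P$. Then $\langle\vol,z\rangle=\pm m!$. Over $L\otimes\Q$ the universal law is additive in the coordinate $t=\log x$. By Lemma \ref{lem:stabilizer}, $\kappa(z)$ is, up to sign, $m!$ times the coefficient of $t^m$.

This functional has two lifts to $x^{-1}\cA$. One is integral and vanishes on $x^{-1}$. The other is rational and invariant, and it takes $m!$ times the coefficient of $t^m$ in a Laurent series. Hence $\e(z)$ is, up to sign, the coboundary of
$$e\coloneqq m!\cdot(\text{coefficient of $t^m$ in }x^{-1})\in L\otimes\Q.$$
(This is a universal Bernoulli number in the sense of Miller \cite{Mil82}, divided by $n$.) There are no nonzero rational invariants of positive degree, so the order of $\e(z)$ is the order of $e$ in $L\otimes\Q/\Z$.

The multiplicative formal group, for which $x=\exp(t)-1$, sends $e$ to $B_n/n$. If $p-1$ divides $n$, then $B_n/n$ has $p$-adic valuation $-1-v_p(n)$ by von Staudt's theorem. The $p$-localization of $\Ext^{1,2n}$ is cyclic of order $p^{1+v_p(n)}$ in this case, and it is zero otherwise \cite[Theorem 5.2.6]{Rav86}.
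\end{proof}

\section{The filtration by support}\label{sec:filtration}

We now give a recursive description of the lowest homology of $Y_\chi$. It is a multiplicative form of a dualizing argument of Charney \cite{Cha80}, which is also used in \cite{GKRWb,KMP22,BMS24}. We need two kinds of commutative $\uF$-algebras.

\begin{defn}
For $W\in\fV$, let $T_W(V)$ be the normalized bar complex of the abelian group $V\otimes_RW$, with the shuffle product. Let $S(V)$ be the exterior algebra on symbols $[v]$ of degree $1$, for $v\in V\setminus\{0\}$, with differential $d[v]=1$. Put
$$M_\chi(W)_n\coloneqq H_{n,n}(Y_\chi(T_W)).$$
\end{defn}

The graded algebra $M_\chi(W)$ is functorial for all $R$-linear maps of $W$. Since $T_0=\uF$, the complex $Y_\chi(T_0)$ is equivalent to $\F$ in weight zero. The complex $S(V)$ is acyclic for $V\neq 0$, so $S\simeq\1$ and $\Delta_\chi=\bigoplus_nH_{n,n}(Y_\chi(S))$.

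Let $T$ be $S$ or $T_W$. The \emph{support} of a basis element of $T(V)$ is the smallest summand $U\subset V$ such that the element lies in $T(U)$. Filtering by the rank of the support gives a multiplicative filtration of $T$ by $\uF$-submodules, with
$$\gr_rT(V)=\bigoplus_{U\subset V,\ \operatorname{rk}U=r}\overline T(U).$$
Here $\overline T(U)$ is the quotient of $T(U)$ by the elements of smaller support.

\subsection{Unimodular generators}

We call a bar symbol $[a_1|\cdots|a_r]$ a \emph{unimodular simplex} of $U$ if $a_1,\dots,a_r$ is a basis of $U$. We also write a bar symbol as a sequence of vertices $(x_0,\dots,x_r)$ up to translation, where $a_i=x_i-x_{i-1}$. The next proof uses the determinant reduction familiar from Lee--Szczarba \cite{LS76} and Ash--Rudolph \cite{AR79}.

\begin{lem}\label{lem:generators}
Let $U$ have rank $r$. Then $H_d(\overline T(U))=0$ for $d<r$. Moreover:
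\begin{enumerate}
\item $H_r(\overline S(U))$ is spanned by the products $[v_1]\cdots[v_r]$, where $v_1,\dots,v_r$ is a basis of $U$.
\item For $W=R^w$, the group $H_r(\overline T_W(U))$ is spanned by the cross products $\sigma_1\times\dots\times\sigma_w$, where $U=U_1\oplus\dots\oplus U_w$ and $\sigma_j$ is a unimodular simplex of $U_j$.
\end{enumerate}
These statements also hold with integer coefficients.
\end{lem}

\begin{proof}
The Eilenberg--Zilber equivalence $T_R(U)^{\otimes w}\simeq T_W(U)$ and its homotopies are natural in $U$, so they respect supports. We may therefore work with $T_R(U)^{\otimes w}$. In this complex, and in $S(U)$, a basis element of degree $d$ has support of rank at most $d$. This gives the vanishing statement.

Let $\sigma=\sigma_1\otimes\dots\otimes\sigma_w$ have degree $r$ and support $U$. Write $x_{j,i}$ for the vertices of $\sigma_j$. The determinant of the $r$ entries of $\sigma$ agrees, up to sign, with that of the $r+w$ vectors $(x_{j,i},e_j)\in U\oplus R^w$. Suppose that it lies in a maximal ideal $\p=(\pi)$.

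Choose a nontrivial linear relation $(\bar d_{j,i})$ among these vectors modulo $\p$, and choose $j_0$ such that some $\bar d_{j_0,i}$ is nonzero. For each $j$ we have $\sum_i\bar d_{j,i}=0$, so either none or at least two of the $\bar d_{j,i}$ are nonzero. In a field with more than two elements, every element is a sum of $l$ nonzero elements for any $l\geq 2$. By the Chinese remainder theorem we can thus choose lifts $d_{j,i}\in R$, each zero or a unit, such that $\sum_id_{j,i}$ is $\pi$ for $j=j_0$ and is zero otherwise. Then
$$\pi^{-1}\sum_{j,i}d_{j,i}(x_{j,i},e_j)=(x,e_{j_0})$$
for some $x\in U$.

Adjoin the vertex $x$ to $\sigma_{j_0}$ and take the boundary. One term is $\pm\sigma$. By Cramer's rule, every other term has determinant $\pm d_{j,i}\pi^{-1}\det\sigma$. Such a term either has smaller support, or has a determinant with one fewer prime factor. Induction proves ii.

For i, take a relation modulo $\p$ among $v_1,\dots,v_r$ and lift its coefficients to elements $d_i$ that are zero or units. Then argue in the same way with the boundary of $[v][v_1]\cdots[v_r]$, where $v=\pi^{-1}\sum d_iv_i$.
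\end{proof}

\subsection{The recursion}

For $U=R^r$, put
$$E^r_\chi(T)_n\coloneqq H_0\big(\GL(U);\chi\otimes H_r(\overline T(U))\otimes M_{\chi^{-1}}(U)_{n-r}\big).$$
These groups have a product, induced by the product of $T$ and by the maps
$$M_{\chi^{-1}}(U)\otimes M_{\chi^{-1}}(U')\to M_{\chi^{-1}}(U\oplus U').$$
Note that $E^0_\chi(T)_n=0$ for $n>0$.

\begin{prop}\label{prop:recursion}
Let $T$ be $S$ or $T_W$. Then $H_{n,d}(Y_\chi(T))=0$ for $d<n$. The support filtration induces a filtration of $H_{n,n}(Y_\chi(T))$, and there are surjections
$$E^r_\chi(T)_n\to\gr_rH_{n,n}(Y_\chi(T)),\qquad 0\leq r\leq n.$$
They are multiplicative and natural in $W$. The one for $r=n$ is an isomorphism.
\end{prop}

\begin{proof}
Let $I_U(V)$ be the vector space with basis the split injections $U\to V$. Then $\GL(U)$ acts freely on the $\uF$-module $I_U$, and $\gr_rT=I_U\otimes_{\GL(U)}\overline T(U)$.

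Consider the groupoid with objects $V'\in\fV$ and automorphism groups $\Hom(V',U)\rtimes\GL(V')$. Sending $V'$ to $U\to U\oplus V'$ is an equivalence from this groupoid to the groupoid of split injections with source $U$. It is compatible with the action of $\GL(U)$, with adding a free module to the target, and with the direct sum of two injections. Replace $V'$ by its dual, so that $\Hom(V',U)$ becomes $V'\otimes U$ and $\chi$ becomes $\chi^{-1}$ on $\GL(V')$. We obtain equivalences
$$\Phi_\chi(I_U)_n\simeq\chi\otimes\Phi_{\chi^{-1}}(T_U)_{n-r}$$
of modules over $A_\chi\simeq A_{\chi^{-1}}$. They are $\GL(U)$-equivariant and compatible with the pairings for $U$, $U'$ and $U\oplus U'$. Applying the bar construction gives multiplicative equivalences
$$Y_\chi(\gr_rT)_n\simeq C_*\big(\GL(U);\chi\otimes\overline T(U)\otimes Y_{\chi^{-1}}(T_U)_{n-r}\big).$$

Now induct on $n$, for all $\chi$ and $T$ at once. For $n>0$ the term with $r=0$ is acyclic. For $r\geq 1$, Lemma \ref{lem:generators} and the induction hypothesis show that the right-hand side has no homology below degree $n$, and that its homology in degree $n$ is $E^r_\chi(T)_n$. The long exact sequences of the filtration give the result.
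\end{proof}

\begin{cor}\label{cor:products}
The spaces $M_\chi(W)_n$ and $(\Delta_\chi)_n$ are finite-dimensional. Moreover:
\begin{enumerate}
\item For $W=R^w$, the products
$$E^*_\chi(T_R)^{\otimes w}\to E^*_\chi(T_W)\quad\text{and}\quad M_\chi(R)^{\otimes w}\to M_\chi(W)$$
along the coordinate lines are surjective.
\item $E^r_\chi(S)$ is spanned by $r$-fold products of elements of $E^1_\chi(S)$.
\end{enumerate}
\end{cor}

\begin{proof}
We prove i by induction on the weight $n$, for all $\chi$. By Lemma \ref{lem:generators}, $E^r_\chi(T_W)_n$ is spanned by classes $(\sigma_1\times\dots\times\sigma_w)\otimes\mu$, and we may assume $r\geq 1$. The class $\mu$ has weight less than $n$, so it is a sum of products $\mu_1\cdots\mu_w$ with $\mu_j\in M_{\chi^{-1}}(U_j)$. For such a product, our class is, up to sign, the product of the classes $\sigma_j\otimes\mu_j$. This proves the first surjection, and Proposition \ref{prop:recursion} gives the second.

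Statement ii follows in the same way, using the decomposition of $U$ given by a basis. The spanning sets of Lemma \ref{lem:generators} consist of finitely many $\GL(U)$-orbits, so finite-dimensionality also follows by induction.
\end{proof}

\section{Twisted homology of semilocal rings}\label{sec:local}

The goal of this section is the following vanishing theorem.

\begin{thm}\label{thm:local}
Let $\chi\colon R^\times\to\F^\times$ be a nontrivial character, and let $s\geq 1$. Suppose that $H_{n-s}(\GL_n(R);\chi)\neq 0$. Then $\chi=\iota^{\pm1}$ for a residue character $\iota$, the number $q(\iota)-1$ divides $n$, and $n\geq N_s(q(\iota))$.
\end{thm}

\subsection{Subdividing an edge}

The units of $R$ enter through the next lemma. Recall that a functor on free modules is polynomial of degree at most $l$ if its $(l+1)$st cross effect vanishes.

\begin{lem}\label{lem:edge}
Let $U$ have rank $r\geq 1$, and write $J=H_r(\overline T_R(U))$.
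\begin{enumerate}
\item If $\chi^{-1}$ is not a residue character, then $H_0(\GL(U);\chi\otimes J)=0$.
\item Let $\iota$ be a residue character. Let $F$ be a functor from finitely generated free $R$-modules to $\F$--vector spaces that is polynomial of degree at most $p-2$, with $F(0)=0$. Then $H_0(\GL(U);\iota^{-1}\otimes J\otimes F(U))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma=(x_0,\dots,x_r)$ be a unimodular simplex. Fix $i$, and put $a=x_i-x_{i-1}$ and $y(c)=x_{i-1}+ca$ for $c\in R$. Let $\sigma(c,c')\in J$ be the simplex obtained by replacing $x_{i-1},x_i$ with $y(c),y(c')$. A simplex with $r+1$ vertices, three of which are collinear, has smaller support. Taking the boundary of the simplex that contains $y(c),y(c'),y(c'')$ therefore gives
$$\sigma(c,c'')=\sigma(c,c')+\sigma(c',c'').$$
Thus $(c')-(c)\mapsto\sigma(c,c')$ defines a map $I\to J$ from the augmentation ideal $I$ of the group ring $\F[R]$. Its image contains $\sigma$.

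Let $H=R\rtimes R^\times$ act on $U$ by the affine maps that send $y(c)$ to $y(uc+b)$ and fix the other vertices of $\sigma$. The linear part of such a map multiplies $a$ by $u$ and is the identity on $U/Ra$. In particular its determinant is $u$. The map $I\to J$ is $H$-equivariant, and the coinvariants of $I$ under the translations are
$$I/I^2\cong R\otimes_\Z\F.$$
The composition factors of this $R^\times$-module are residue characters. In case i we conclude that $H_0(H;\chi\otimes I)=0$, so $\sigma$ vanishes in the coinvariants. By Lemma \ref{lem:generators}, this proves i.

For ii, suppose that $F$ has degree $l$. Its $l$th cross effect is additive in each variable. Hence its value on $(U,\dots,U)$ is a quotient of a sum of copies of $(U\otimes_\Z\F)^{\otimes l}$. The natural map from this value to $F(U)$ has a cokernel of smaller degree. By right exactness and induction, we may assume that $F(U)=(U\otimes_\Z\F)^{\otimes l}$ with $1\leq l\leq p-2$.

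Let $K_i$ be the kernel of $F(U)\to F(U/Ra)$, and filter it by the number $j$ of tensor factors lying in $Ra$. Translations act trivially on the graded pieces, and $u\in\Zp^\times$ acts by $u^j$, where $1\leq j\leq l$. Such a $u$ acts trivially on $\iota^{-1}\otimes I/I^2$. Taking $u$ to be a primitive root modulo $p$ gives $H_0(H;\iota^{-1}\otimes I\otimes K_i)=0$. Hence $\sigma\otimes K_i$ vanishes in the coinvariants. The vectors $x_i-x_{i-1}$ form a basis of $U$, so $F(U)=K_1+\dots+K_r$.
\end{proof}

\subsection{The algebras $M_\chi(W)$}

\begin{prop}\label{prop:M}
If neither $\chi$ nor $\chi^{-1}$ is a residue character, then $M_{\chi^{\pm1}}(W)_n=0$ for $n>0$. If $\iota$ is a residue character and $q=q(\iota)$, then there are natural isomorphisms
$$M_{\iota^{-1}}(W)_n\cong\Gamma^n(W\otimes_\iota\F)\qquad\text{for }n\leq(p-2)(q-1).$$
\end{prop}

\begin{proof}
For the first statement, induct on $n$. The groups $E^r_{\chi^{\pm1}}(T_R)_n$ vanish for $r<n$ by the induction hypothesis, and for $r=n$ by Lemma \ref{lem:edge}. Corollary \ref{cor:products} then gives the result for all $W$.

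For the second statement, we first show that $M_\iota(-)_n$ is polynomial of degree at most $p-2$ when $n<(p-2)(q-1)$. Let $n_0$ be the least positive weight in which $M_\iota(R)$ is nonzero; if there is none, there is nothing to prove. By Corollary \ref{cor:products}, the $l$th cross effect of $M_\iota(-)_n$ vanishes when $n<ln_0$. In particular $M_\iota(-)_{n_0}$ is additive, so $M_\iota(R)_{n_0}$ is a nonzero module over $R\otimes_\Z\F$.

A scalar $u\in R^\times$ has the same effect on $V\otimes W$ whether it acts on $V$ or on $W$. Since scalars are central in $\GL(V)$, the action of $u$ on $M_\iota(R)_{n_0}$ through $W=R$ is multiplication by $\iota(u)^{-n_0}$. Thus $\iota^{-n_0}$ is a residue character. It follows that $n_0\equiv-p^a$ modulo $q-1$, with $1\leq p^a\leq q/p$. Therefore
$$(p-1)n_0\geq(p-1)(q-1-q/p)\geq(p-2)(q-1),$$
which gives the bound on the degree.

Now let $n\leq(p-2)(q-1)$. By Lemma \ref{lem:edge}, $E^r_{\iota^{-1}}(T_R)_n=0$ for $r<n$. By Corollary \ref{cor:products}, the same holds for $T_W$. Hence $M_{\iota^{-1}}(W)_n=N(W)\otimes_\iota\F$, where $U=R^n$ and $N(W)$ is the $R$-module
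$$N(W)\coloneqq H_0\big(\GL(U);{\det}^{-1}\otimes_\Z H_n(\overline T_W(U);\Z)\big).$$
If $e_1,\dots,e_w$ is a basis of $W$, then Lemma \ref{lem:generators} gives a generating set for $N(W)$ with one element $\sigma_1\times\dots\times\sigma_w$ for each sequence of ranks $n_1+\dots+n_w=n$.

The mixed volume
$$[a_1|\cdots|a_n]\mapsto\tfrac1{n!}\,a_1\wedge\dots\wedge a_n\in\textstyle\bigwedge^nU\otimes_R\Sym^n_R(W)\otimes\Q$$
is an equivariant cocycle on $U\otimes_RW$, and it vanishes on chains of smaller support. It sends the generator above to $\prod_je_j^{n_j}/n_j!$. These elements are a basis of $\Gamma^n(W)$, so the mixed volume is a natural isomorphism $N(W)\cong\Gamma^n(W)$.
\end{proof}

\subsection{The stability Hopf algebra}

\begin{prop}\label{prop:upper}
Let $\iota$ be a residue character and $q=q(\iota)$. Then $\dim(\Delta_\iota)_n\leq 1$ for $n\leq(p-2)(q-1)$.
\end{prop}

\begin{proof}
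By Lemma \ref{lem:generators} and Proposition \ref{prop:M}, $E^1_\iota(S)_n$ has dimension at most one in this range. By Corollary \ref{cor:products}, it suffices to show that $E^2_\iota(S)_n=0$ in this range.

Let $v_1,v_2$ be a basis of $U=R^2$, with dual coordinates $x_1,x_2$. Restricting a functional on $E^2_\iota(S)_n$ to $[v_1][v_2]\otimes\Gamma^{n-2}(U\otimes_\iota\F)$ gives a homogeneous polynomial $f(x_1,x_2)$ of degree $n-2$. This polynomial determines the functional. In $H_2(\overline S(U))$, for $u\in R^\times$, we have the relations
$$[uv_1][v_2]=[v_1][v_2]=[v_1][uv_2],$$
$$[v_1][v_2]=[v_1][v_1+v_2]+[v_1+v_2][v_2].$$

The first relations give $f(c^{-1}x_1,x_2)=cf(x_1,x_2)=f(x_1,c^{-1}x_2)$ for $c\in\F_q^\times$. Hence all exponents in $f$ are congruent to $-1$ modulo $q-1$, and $(x_1x_2)^{q-2}$ divides $f$. The last relation gives
$$f(x_1,x_2)=f(x_1-x_2,x_2)+f(x_1,x_2-x_1),$$
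so $(x_1-x_2)^{q-2}$ divides $f$. Rescaling $x_2$, we see that $f$ vanishes to order at least $q-2$ at all $q+1$ points of $\mathbb P^1(\F_q)$. Since $n-2<(q+1)(q-2)$, we have $f=0$.
\end{proof}

\begin{prop}\label{prop:h}
Let $\iota$ be a residue character and $q=q(\iota)$. There is a class $h\in H_{q-2}(\GL_{q-1}(R);\iota)$ such that $\e(h)=y\in H^1(\mathbb G_{a(1)};\F)$.
\end{prop}

\begin{proof}
Let $m=q-2$, and let $P=V^*\rtimes\GL(V)$ be as in Section \ref{sec:euler}. With $U=V^*$, we have $C_*(P;\iota)\simeq\Phi_{\iota^{-1}}(T_R)_m$. Since $A_{\iota^{-1}}$ is acyclic in weights $1,\dots,m$, this complex is equivalent to $Y_{\iota^{-1}}(T_R)_m$. By Proposition \ref{prop:recursion}, $H_m(P;\iota)$ surjects onto $E^m_{\iota^{-1}}(T_R)_m$. The pairing with $\vol$ factors through this quotient, where it takes the value $1$ on a unimodular simplex. Hence $\langle\vol,z\rangle\neq 0$ for some $z$, and Lemma \ref{lem:detect} applies.
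\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:local})]
Suppose first that neither $\chi$ nor $\chi^{-1}$ is a residue character. The group $R^\times$ acts trivially on $H_1(\overline S(R))=\F$, and $\chi$ is nontrivial. Together with Proposition \ref{prop:M}, this gives $E^1_\chi(S)=0$. By Corollary \ref{cor:products}, $\Delta_\chi=\F$. Proposition \ref{prop:hopf} now shows that $H_d(\GL_n(R);\chi)=0$ for $d<n$.

By duality it remains to treat $\chi=\iota$. Put $q=q(\iota)$. The homologies of $A_\iota$ and $Y_\iota(\1)$ lie in weights divisible by $q-1$. In particular $\Delta_\iota$ is a commutative Hopf algebra in even degrees, and
$$(\Delta_\iota)_{q-1}\cong H_{q-2}(\GL_{q-1}(R);\iota).$$
This is nonzero by Proposition \ref{prop:h}.

Let $\theta$ be a nonzero element of weight $q-1$ in the dual Hopf algebra $\Delta_\iota^\vee$, and choose $t\in(\Delta_\iota)_{q-1}$ with $\langle\theta,t\rangle=1$. Both are primitive, so $\langle\theta^j,t^j\rangle=j!$. Thus $\theta^j\neq 0$ for $j<p$. By Proposition \ref{prop:upper}, $\theta^j$ spans weight $j(q-1)$ for $j\leq p-2$. Every other algebra generator has weight at least $(p-1)(q-1)$. In weights less than $p(q-1)$, the only decomposable monomials are therefore the powers of $\theta$, and these are nonzero.

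It follows that a minimal presentation of $\Delta_\iota^\vee$ has generators in weights at least $q-1$ and relations in weights at least $p(q-1)$. Proposition \ref{prop:hopf} completes the proof.
\end{proof}

\section{The stable range}\label{sec:global}

\subsection{Volodin spaces}

For a ring $\Lambda$, let $F_n(\Lambda)$ be the homotopy fiber of $B\GL_n(\Lambda)\to B\GL_\infty(\Lambda)^+$. Each partial order on $\{1,\dots,n\}$ determines a group of unipotent triangular matrices. The \emph{Volodin space} $X_n(\Lambda)\subset B\GL_n(\Lambda)$ is the union of the classifying spaces of these groups. Let $V_n(\Lambda)$ be the homotopy fiber of this inclusion. We use two theorems of Suslin.

\begin{thm}[Suslin]\label{thm:suslin}
Let $\Lambda$ be a ring of stable rank at most $r$.
\begin{enumerate}
\item $X_\infty(\Lambda)$ is naturally the homotopy fiber of $B\GL_\infty(\Lambda)\to B\GL_\infty(\Lambda)^+$ \textup{(\cite{Sus81}; see also \cite[Chapter 11]{Lod98})}.
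\item For $i\geq 1$, the map $\pi_{i-1}V_n(\Lambda)\to\pi_{i-1}V_{n+1}(\Lambda)$ is surjective for $n\geq r+i-1$ and bijective for $n\geq r+i$ \textup{\cite{Sus82}}.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:compare}
Let $n\geq 2$. With coefficients in $\Zp$ or $\F$, the maps
$$H_d(X_n(\cO))\to H_d(F_n(\cO))\to H_d(F_n(R))$$
are isomorphisms of finitely generated modules for $d\leq n-2$. Their composition is surjective for $d=n-1$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:suslin}, there is a natural map $X_n(\Lambda)\to F_n(\Lambda)$ over $B\GL_n(\Lambda)$. On homotopy fibers it is $V_n(\Lambda)\to V_\infty(\Lambda)$, so it is $(n-r)$-connected. We may take $r=2$ for $\cO$ and $r=1$ for $R$.

Each triangular group over $\cO$ is finitely generated and nilpotent, and its $p$-localization is the corresponding group over $R$. The family of triangular groups is closed under intersection. By Mayer--Vietoris, $X_n(\cO)\to X_n(R)$ is an isomorphism on $\Zp$-homology, and this homology is finitely generated.

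Hence the composition is an isomorphism for $d\leq n-2$ and a surjection for $d=n-1$. The first map is surjective for $d\leq n-2$, so both maps are isomorphisms there.
\end{proof}

For the trivial character we use the theorem of Bernard--Miller--Sroka \cite{BMS24}. For a ring of stable rank one, and coefficients in which $2$ is invertible, it says that $H_d(\GL_{n-1})\to H_d(\GL_n)$ is bijective for $d\leq n-2$ and surjective for $d\leq n-1$. In particular,
\begin{equation}\label{eq:BMS}
H_d(\GL_\infty(R),\GL_n(R);\F)=0\qquad\text{for }d\leq n.
\end{equation}

\begin{prop}\label{prop:fiber}
Let $d$ be the least degree with $\widetilde H_d(F_n(R);\F)\neq 0$, and suppose that $d\leq n-2$. Then there is a residue character $\iota$ such that $q(\iota)-1$ divides $n$ and $n\geq N_{n-d}(q(\iota))$.
\end{prop}

\begin{proof}
We have $\pi_1B\GL_\infty(R)^+=R^\times$. Since $F_n(R)$ has no reduced homology below degree $d$, the relative Serre spectral sequence gives
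\begin{equation}\label{eq:serre}
H_{d+1}(B\GL_\infty(R)^+,B\GL_n(R);\chi)\cong H_0(R^\times;\chi\otimes\widetilde H_d(F_n(R);\F))
\end{equation}
for every character $\chi$. The space $\widetilde H_d(F_n(R);\F)$ is finite-dimensional, $R^\times$ is abelian, and $\F$ is algebraically closed. Hence the right-hand side is nonzero for some $\chi$. This character is nontrivial by \eqref{eq:BMS}.

Since $B\GL_\infty(R)^+$ is an $H$-space, its fundamental group acts trivially on the homology of its universal cover. Its homology with coefficients in a nontrivial character therefore vanishes. Thus the left-hand side of \eqref{eq:serre} is $H_d(\GL_n(R);\chi)$, and Theorem \ref{thm:local} applies.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof (of Theorem \ref{thm:main}, Statements i and iii)]
We may assume $n\geq s$. Under either hypothesis, Proposition \ref{prop:fiber} shows that $\widetilde H_d(F_n(R);\F)=0$ for $d\leq n-s$. By Proposition \ref{prop:compare} and Nakayama's lemma, $\widetilde H_d(F_n(\cO);\Zp)=0$ in the same range. Since $SK_1(\cO)=0$ \cite{BMS67}, there is a fiber sequence
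$$F_n(\cO)\to B\SL_n(\cO)\to B\SL_\infty(\cO)^+.$$
Its Serre spectral sequence gives the result.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:main}, Statement ii)]
Choose $\iota$ with $q(\iota)=q$. We first lift the class $h$ of Proposition \ref{prop:h} to $\cO$. Since $q-1<N_2(q)$, Proposition \ref{prop:fiber} shows that $F_{q-1}(R)$ has no reduced homology below degree $q-2$. Thus \eqref{eq:serre} holds for $n=q-1$ and $d=q-2$. Together with Proposition \ref{prop:compare}, this shows that both maps in
$$H_{q-2}(X_{q-1}(\cO);\F)\to H_{q-2}(F_{q-1}(R);\F)\to H_{q-2}(\GL_{q-1}(R);\iota)$$
are surjective. Hence $h$ lifts to $H_{q-2}(\GL_{q-1}(\cO);\iota)$.

The $E_\infty$-algebra $\bigoplus_nC_*(\GL_n(\cO);\iota)[-n]$ maps to the corresponding algebra for $R$. In its homology, put
$$b\coloneqq\beta Q_{p-1}(h)\in H_{p(q-1)-2}(\GL_{p(q-1)}(\cO);\iota).$$
By Proposition \ref{prop:Einfty} and Lemma \ref{lem:detect}, $\e(h)$ and $\e(b)$ are the exterior and polynomial generators of $H^*(\mathbb G_{a(1)};\F)$. Hence $b^i$ and $hb^i$ are nonzero for all $i$. This shows that
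$$H_{n-s}(\GL_n(\cO);\iota)\neq 0\qquad\text{for }n=N_s(q).$$

For this $n$, stabilization for $\SL_n(\cO)$ is injective in degrees below $n-s$, by Statement i. Suppose it were also injective in degree $n-s$. The group $\cO^\times$ acts trivially on the homology of $\SL_\infty(\cO)$. Therefore $-1\in\cO^\times$ would act trivially on $H_d(\SL_n(\cO);\Zp)$ for $d\leq n-s$, and also on $H_d(\SL_n(\cO);\F)$, since $p$ is odd. It would then act by $-1$ on $\iota\otimes H_d(\SL_n(\cO);\F)$. The Hochschild--Serre spectral sequence of the determinant would give $H_{n-s}(\GL_n(\cO);\iota)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{cor:slope})]
If $0\leq d\leq\lambda n-1$, then $s=n-d$ satisfies $s\geq 2$ and $n\leq\frac12(s-1)p(q-1)<N_s(q)$. On the other hand, for $n=N_{2i}(q)$ and $i\geq 1$, stability fails in degree $n-2i=\lambda n$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:AN}, Statement ii)]
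Take $\cO=\Z$ and $n=p(p-1)$. After localizing at $p$, the group $H_d(\GL_n(\Z);\det)$ is the part of $H_d(\SL_n(\Z);\Zp)$ on which $-1\in\Z^\times$ acts by $-1$. It vanishes for $d=n-3$ by Theorem \ref{thm:main}. Hence the class $b$ above lies in $H_{n-2}(\GL_n(\Z);\det)\otimes\F$.

Some integral class therefore has nonzero image in $H^2(\mathbb G_{a(1)};\F)$. The category $\fC_\iota$ maps to the category of formal group laws, so by naturality this class has nonzero image in the $p$-localization of $\Ext^{2,2p(p-1)}$. That group has order $p$ and is generated by $\beta_1$ \cite[\S4.4]{Rav86}. Thus the image of $\e$ contains $\beta_1$. It contains $\alpha_1$ by Statement i, and it is a subring.
\end{proof}

\appendix
\section{A vanishing range from a presentation}\label{app}

The principle that the stability Hopf algebra controls homology below the diagonal is due to Randal-Williams \cite{RW25}. We need a version with exact constants, which we deduce from the resolution of Gruenberg \cite{Gru60}.

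\begin{prop}\label{prop:hopf}
Let $A$ be an augmented differential graded algebra over $\F$ with a nonnegative weight grading, such that $A\simeq\F$ in weight zero. Let $C=H_{*,*}(\F\otimes_A^{\mathbb L}\F)$. Suppose that $C_{n,d}=0$ for $d<n$, and put $\Delta=\bigoplus_nC_{n,n}$.
\begin{enumerate}
\item If $\Delta=\F$, then $H_{n,d}(A)=0$ for $d<n$.
\item Suppose that the coalgebra $C$ underlies a commutative Hopf algebra, as it does when $A$ is an $E_\infty$-algebra. Suppose that $\Delta$ has finite type, and that $\Delta^\vee$ has a presentation with generators in weights at least $a$ and relations in weights at least $N$, where $N\geq a\geq 1$. Put $n_{2i}=iN$ and $n_{2i+1}=iN+a$. Then $H_{n,n-s}(A)=0$ for $s\geq 1$ and $n<n_s$.
\end{enumerate}
\end{prop}

\begin{proof}
The algebra $A$ is equivalent to the cobar construction on its bar construction. Filtering by cobar length gives a spectral sequence from $\Cotor_C(\F,\F)$ to $H_{*,*}(A)$. It converges because the filtration is finite in each weight. A class in $\Cotor^j$ of internal bidegree $(n,t)$ contributes to $H_{n,t-j}(A)$. If $\Delta=\F$, then $t\geq n+j$ for all such classes, which proves i.

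For ii, note that $\Delta$ is a Hopf subalgebra of $C$. The augmentation ideal of $C'=\F\otimes_\Delta C$ lies in bidegrees with $t\geq n+1$. There is a Cartan--Eilenberg spectral sequence \cite[Theorem A1.3.14]{Rav86}
$$\Cotor^j_\Delta(\F,\Cotor^l_{C'}(\F,\F))\Longrightarrow\Cotor_C^{j+l}(\F,\F).$$
A class on the left has $t\geq n+l$, so it contributes to the homology of $A$ in degree at least $n-j$. It is therefore enough to show that $\Cotor_\Delta^j(\F,M)$ vanishes in weights less than $n_j$, for every comodule $M$ in nonnegative weights. Filtering $M$ by weight reduces this to the case $M=\F$.

Write $\Delta^\vee=T/J$, where $T$ is the free associative algebra on the generators, and let $I\supset J$ be the augmentation ideal of $T$. Left ideals of $T$ are free, so
$$\cdots\to J^2/J^3\to JI/J^2I\to J/J^2\to I/JI\to T/J\to\F\to 0$$
is a free resolution over $T/J$. Its term in degree $2i$ is $J^i/J^{i+1}$, which lies in weights at least $iN$. Its term in degree $2i+1$ is $J^iI/J^{i+1}I$, which lies in weights at least $iN+a$. Since $\Cotor^j_\Delta(\F,\F)$ is dual to $\Tor_j^{\Delta^\vee}(\F,\F)$, the result follows.
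\end{proof}

\end{document}
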